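\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\sca}{\mathrm R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\title[Parabolicity from scalar curvature alone]{Parabolicity of $3$-manifolds from scalar curvature alone\\ and rigidity of stable minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete $3$-manifold with finitely many ends and finite first Betti number is conformally parabolic if the negative part of its scalar curvature lies in $L^{3/2}$, and parabolic if its scalar curvature is at least $c/(1+r)$. Spectral bounds suffice, and the thresholds are sharp. As a consequence, the Chodosh--Li--Stryker rigidity theorem for stable minimal hypersurfaces in $4$-manifolds holds without bounded geometry and with linearly decaying scalar curvature.
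\end{abstract}

\maketitle

\noindent MSC (2020): 53C21, 31C12, 53C42, 35J92.

\smallskip
\noindent\underline{Keywords}: scalar curvature, parabolicity, $p$-Hawking mass, stable minimal hypersurfaces.

\section{Introduction}

The first potential-theoretic invariant of a noncompact manifold is its type. The manifold is $p$-parabolic if all its compact subsets have zero $p$-capacity. For $p=2$ this is recurrence of Brownian motion, and for $p$ equal to the dimension it is a conformal invariant. On surfaces the type is decided by curvature. By the theorems of Blanc--Fiala \cite{BlF} and Huber \cite{Hub}, a complete surface whose Gauss curvature has integrable negative part is parabolic. A spectral version of this fact is the reason why complete two-sided stable minimal surfaces in $3$-manifolds with $\Ric\ge0$ are totally geodesic \cite{FCS}.

In dimension $3$, one would like to replace the Gauss curvature with the scalar curvature $\sca$. The classical route goes through the volume of geodesic balls, which $\sca$ does not control, and the known results make up for this with further hypotheses. The Huber-type theorems of Schoen--Yau \cite{SY}, Carron--Herzlich \cite{CH} and Ma--Qing \cite{MQ} concern locally conformally flat metrics or a fixed conformal background. The results of Munteanu--Wang \cite{MW1,MW2} on type and volume growth use a lower bound on the Ricci curvature. The sharp gradient estimates of \cite{MW1,CCLT,CM} apply to Green functions that vanish at infinity.

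The same obstacle arises for stable minimal hypersurfaces in a $4$-manifold $X$. Chodosh, Li and Stryker \cite{CLS} showed that they need not be rigid if one only assumes positive sectional curvature, or uniformly positive Ricci curvature. They proved rigidity when $X$ has nonnegative sectional curvature, $\sca_X\ge1$, and weakly bounded geometry. Hong \cite{Hong} obtained related results for hypersurfaces of finite topology. In \cite{CLS}, bounded geometry serves to control the volume near a family of $\mu$-bubbles, and hence to build cutoff functions.

This leaves open whether scalar curvature alone decides the type of a $3$-manifold of finite topology, and how much curvature the rigidity theorem really needs. We answer the first question with sharp thresholds. Below, $d$ is the distance from a fixed point.

\begin{theorem}\label{thm:type}
Let $(M,g)$ be a connected, complete, noncompact Riemannian $3$-manifold with finitely many ends and finite first Betti number. Assume that
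\begin{equation}\label{eq:spectral}
\int_M \gamma|\nabla\phi|^2+(\sca+V)\phi^2\ \ge\ \int_M Q\phi^2\qquad\text{for all }\phi\in C^\infty_c(M),
\end{equation}
where $0\le\gamma<6$, $0\le V\in L^{3/2}(M)$, and $Q\ge0$ is continuous.
\begin{enumerate}
\item $M$ is $p$-parabolic for every $p\in[3,4]$. In particular, it is conformally parabolic.
\item If $1<p<3$ and $Q\ge c(1+d)^{1-p}$ for some $c>0$, then $M$ is $p$-parabolic.
\end{enumerate}
\end{theorem}

For $\gamma=0$, $Q=0$ and $V=\sca_-$, item (1) is a Huber theorem under the scale-invariant condition $\int\sca_-^{3/2}<+\infty$. The constant $6$, the exponent $1-p$ and both topological assumptions are optimal, and $L^{3/2}$ cannot be replaced by any $L^q$ with $q>3/2$; see Section \ref{sec:sharp}.

The case $p=2$ applies to the second question. We write $\Ric_2\ge0$ if $\sec(e_0,e_1)+\sec(e_0,e_2)\ge0$ for all orthonormal triples. Nonnegative sectional curvature implies this condition.

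\begin{theorem}\label{thm:stable}
Let $X$ be a connected Riemannian $4$-manifold with $\sca_X\ge c(1+d_X)^{-1}$ for some $c>0$. Let $M^3\to X$ be a connected, complete, two-sided, stable minimal immersion with unit normal $n$. Assume that either
\begin{enumerate}
\item[(a)] $X$ satisfies $\Ric_2\ge0$, or
\item[(b)] $\Ric_X\ge0$, and $M$ has finitely many ends and finite first Betti number.
\end{enumerate}
Then $M$ is totally geodesic and $\Ric_X(n,n)=0$ along $M$.
\end{theorem}

No upper curvature bound is imposed on $X$, and in (b) the linear decay is optimal. For uniformly positive $\sca_X$, case (a) may have been freed from bounded geometry in recent work of Hong and Wang. We were not able to consult that work, and we claim no priority for this special case.

The proof follows an idea of Benatti and Fogagnolo \cite{BF}. They treat the exponent in the $p$-Hawking mass of \cite{AMO,AMMO} as a free parameter, chosen so that the level set flow can be controlled with very little information on the metric. They integrate the monotonicity formula by an ODE comparison, and then transfer the outcome to the exponent of geometric interest. For $p<3$ the comparison starts from infinity, and their $W^{1,q}$ asymptotics on $C^0$-asymptotically flat ends remove the boundary term there.

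We have no information at infinity, so we move the exponent above the dimension, to $p=4$. This has two effects. First, points have positive capacity and the comparison can start from the pole, where a barrier removes the boundary term. Second, the integral $\int|\nabla u|^3$ controlled by the Hawking mass is now the average length of the flow lines of the potential $u$. Completeness therefore enters the estimate directly. The other exponents are reached by interpolation.

The Bochner--Gauss--Bonnet computation on level sets is due to Stern \cite{Ste}; for $p$-harmonic functions with $p<3$ see \cite{AMMO,CCLT,HMT}. Testing a spectral inequality with $|\nabla u|^{1/2}$ is a device of Munteanu--Wang \cite{MW1} and Chodosh--Li \cite{CL}, and the latter also use cutoffs of small $3$-energy. The threshold $\gamma<6$ appears in the band inequalities of \cite{HKKZ}.

\medskip
Finally, the method gives a local comparison theorem of Bishop type, with capacity in place of volume. It requires no condition on the mean curvature of the boundary.

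\begin{theorem}\label{thm:bishop}
Let $\overline\Omega$ be a compact connected Riemannian $3$-manifold with nonempty connected boundary, $b_1(\Omega)=0$ and $\sca\ge0$. Then, for every interior point $o$,
\[
\capa_4(\{o\},\Omega)\le\frac{4\pi}{27\,\dist(o,\partial\Omega)}.
\]
Equality holds for the center of a Euclidean ball.
\end{theorem}

In Section \ref{sec:prelim} we construct the potential and establish the monotonicity formula in weak form. In Section \ref{sec:main} we integrate it from the pole, prove the three theorems, and discuss their sharpness.

\medskip
\noindent\textbf{Consequences and other questions.} Theorem \ref{thm:type} gives a finite point compactification theorem in quasiconformal classes (Corollary \ref{cor:huber}) and an analogue of Fischer-Colbrie's theorem on finite index (Corollary \ref{cor:index}). We do not characterize equality in Theorem \ref{thm:bishop}, and we do not know whether linear decay is optimal in Theorem \ref{thm:stable}(a).

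\medskip
\noindent\textbf{AI usage.} This text and its proofs were produced by an AI system.

\section{Preliminaries on the $4$-harmonic potential and its Hawking mass}\label{sec:prelim}

\begin{center}
\fbox{\parbox{0.93\textwidth}{In what follows, $(M,g)$ is a smooth connected Riemannian $3$-manifold without boundary, $o\in M$, and $d=\dist(o,\cdot)$. The set $\Omega\Subset M$ is a connected open neighborhood of $o$ with smooth nonempty boundary. We assume that
\[
N=b_1(M)+b_0(M\smallsetminus\Omega)
\]
is finite. Integrals with no specified domain are volume integrals over $\Omega$.}}
\end{center}

\subsection{$p$-capacity and the potential with a pole}
For a compact subset $K$ of an open set $U\subseteq M$, we set
\[
\capa_p(K,U)=\inf\Big\{\int_U|\nabla v|^p:\ v\in C_c(U)\cap W^{1,p}(U),\ v\ge1\text{ on }K\Big\}.
\]
The manifold $M$ is $p$-parabolic if $\capa_p(K,M)=0$ for every compact $K$.

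By Morrey's embedding $W^{1,4}(\Omega)\subset C(\overline\Omega)$, the capacity of $\{o\}$ for $p=4$ is positive. Define $T>0$ by
\begin{equation}\label{eq:T}
\capa_4(\{o\},\Omega)=T^{-3}.
\end{equation}
The \emph{potential} of $\Omega$ is the unique minimizer $u$ of $\int|\nabla v|^4$ in the class
\[
\mathcal C=\{v\in W^{1,4}(\Omega):\ v(o)=0,\ v=T\text{ on }\partial\Omega\}.
\]
It is $4$-harmonic in $\Omega\smallsetminus\{o\}$ and satisfies $0\le u\le T$. We write $f=|\nabla u|$, so that $\int f^4=T$.

\begin{lemma}\label{lem:basic}
The potential has the following properties.
\begin{enumerate}
\item For every $\zeta\in W^{1,4}_0(\Omega)$,
\begin{equation}\label{eq:flux}
\int f^2\ip{\nabla u}{\nabla\zeta}=-\zeta(o).
\end{equation}
In particular, for $0<t\le T$,
\begin{equation}\label{eq:length}
\int_{\{u<t\}}f^4=t,\qquad\quad \dist(o,\partial\Omega)\le\int_{\{u<T\}}f^3.
\end{equation}
\item If $K\subset\Omega$ is a smooth compact connected domain containing $o$, then $\max_Ku$ is bounded by a constant that depends on $(K,g)$ but not on $\Omega$.
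\item $\int_{\{u<\delta\}}f^3=o(\delta^2)$ as $\delta\to0^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $\zeta-\zeta(o)(1-u/T)$ vanishes at $o$ and on $\partial\Omega$, so it is an admissible variation. Together with $\int f^4=T$, this gives \eqref{eq:flux}. For \eqref{eq:length}, take $\zeta=(t-u)_+$ and $\zeta=(\dist(o,\partial\Omega)-d)_+$, and recall that $f=0$ almost everywhere on each level set of $u$.

(2) Let $t=\max_Ku$. Morrey's inequality on $K$ and \eqref{eq:length} give $t\le C_K\|f\|_{L^4(K)}\le C_K\,t^{1/4}$.

(3) By the strong maximum principle, $u>0$ on $\overline\Omega\smallsetminus\{o\}$. On a small punctured ball around $o$,
\[
\Delta_4\,d^{1/2}=\tfrac18\,d^{-3/2}\Big(\Delta d-\frac3{2d}\Big)>0 .
\]
The comparison principle then yields $u\ge c\,d^{1/2}$ near $o$, so $|\{u<\delta\}|\le C\delta^6$. By H\"older's inequality and \eqref{eq:length}, $\int_{\{u<\delta\}}f^3\le\delta^{3/4}|\{u<\delta\}|^{1/4}\le C\delta^{9/4}$.
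\end{proof}

\subsection{The $\eps$-regularization}
Let $u_\eps$ minimize $\int(|\nabla v|^2+\eps^2)^2$ in $\mathcal C$, and set $f_\eps=|\nabla u_\eps|$. Then $0\le u_\eps\le T$ and
\begin{equation}\label{eq:reg}
\Div\big((f_\eps^2+\eps^2)\nabla u_\eps\big)=0\qquad\text{in }\Omega\smallsetminus\{o\}.
\end{equation}
By \cite{Tol} and Schauder theory, $u_\eps$ is smooth in $\Omega\smallsetminus\{o\}$. As $\eps\to0^+$, the functions $u_\eps$ form a minimizing family for $\int|\nabla v|^4$. By uniform convexity, $u_\eps\to u$ strongly in $W^{1,4}(\Omega)$, and hence uniformly.

\begin{lemma}\label{lem:topology}
If $t\in(0,T)$ is a regular value of $u_\eps$, the closed surface $\Sigma_t=\{u_\eps=t\}$ has at most $N$ components. In particular, $\chi(\Sigma_t)\le2N$.
\end{lemma}

\begin{proof}
Extend $u_\eps$ by $T$ outside $\Omega$. Every component of $M\smallsetminus\Sigma_t$ contains either $o$ or a component of $M\smallsetminus\Omega$, since otherwise replacing $u_\eps$ by $t$ on it would lower the energy. Consider the connected graph whose vertices are the components of $M\smallsetminus\Sigma_t$ and whose edges are the components of $\Sigma_t$. It has at most $1+b_0(M\smallsetminus\Omega)$ vertices. It is a homotopy retract of $M$, so its first Betti number is at most $b_1(M)$. Hence it has at most $N$ edges.
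\end{proof}

We introduce the notation
\[
s_\eps=\sqrt{f_\eps},\qquad Z_\eps=s_\eps\nabla u_\eps,\qquad \kappa_\eps=1+\frac{2f_\eps^2}{f_\eps^2+\eps^2}\in[1,3].
\]

\begin{lemma}\label{lem:bochner}
We have $s_\eps\in W^{1,2}_{\rm loc}(\{0<u_\eps<T\})$. For all $\psi,\xi\in C^\infty_c(0,T)$ with $\psi\ge0$,
\begin{align}
\int\psi(u_\eps)\Big(\frac\sca2f_\eps+3|\nabla s_\eps|^2\Big)+2\kappa_\eps\psi'(u_\eps)\ip{\nabla s_\eps}{Z_\eps}&\le4\pi N\int_0^T\psi\,dt,\label{eq:bochner-eps}\\
\int2(\kappa_\eps-2)\,\xi(u_\eps)\ip{\nabla s_\eps}{Z_\eps}&=\int\xi'(u_\eps)f_\eps^3.\label{eq:identity-eps}
\end{align}
\end{lemma}

\begin{proof}
We drop the subscript $\eps$. On $\{f>0\}$, let $\nu=\nabla u/f$ and $f_\nu=\ip{\nabla f}\nu$. Let $h$, $H$ and $K_\Sigma$ be the second fundamental form, the mean curvature and the Gauss curvature of the level sets. Equation \eqref{eq:reg} reads
\[
H=-\kappa f_\nu/f,\qquad\text{and so}\qquad\Delta u=f_\nu+Hf=(1-\kappa)f_\nu.
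\]
Consider the vector field
\[
Y=\nabla f-(\Delta u)\nu=\nabla^\top f+\kappa f_\nu\nu .
\]
Bochner's formula and the identity $|\nabla^2u|^2=f^2|h|^2+2|\nabla^\top f|^2+f_\nu^2$ give
\begin{equation}\label{eq:divY}
\Div Y=f\big(|h|^2+\Ric(\nu,\nu)-H^2\big)+\frac{|\nabla^\top f|^2+\kappa f_\nu^2}{f}.
\end{equation}

We use \eqref{eq:divY} twice. First, $|h|^2\ge H^2/2$ implies
\[
\Div Y\ge f\Ric(\nu,\nu)+\Big(\kappa-\frac{\kappa^2}2\Big)\frac{f_\nu^2}{f}.
\]
Since $\kappa\le2$ on $\{f\le\eps\}$, the function $\Div Y$ is bounded below on $\{f>0\}\cap\operatorname{supp}\psi(u)$. Second, by the Gauss equation,
\[
|h|^2+\Ric(\nu,\nu)-H^2=\frac\sca2-K_\Sigma+\frac{|h|^2-H^2}2\ge\frac\sca2-K_\Sigma-\frac{H^2}4 .
\]
As $\kappa-\kappa^2/4\ge3/4$ for $\kappa\in[1,3]$, we obtain
\begin{equation}\label{eq:divY2}
\Div Y\ge f\Big(\frac\sca2-K_\Sigma\Big)+\frac34\frac{|\nabla f|^2}f.
\end{equation}

Let $\beta_j:[0,+\infty)\to[0,1]$ be smooth nondecreasing functions that vanish near $0$ and converge to $1$ on $(0,+\infty)$. We have $\ip Y{\nabla f}\ge0$ and $\ip Y{\nabla u}=\kappa\ip{\nabla f}{\nabla u}$. Integration by parts gives
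\[
\int\psi(u)\beta_j(f)\Div Y\le-\int\beta_j(f)\,\kappa\,\psi'(u)\ip{\nabla f}{\nabla u}.
\]
The integrand on the right is bounded uniformly in $j$. By Fatou's lemma, $\psi(u)\Div Y$ is integrable on $\{f>0\}$, and the inequality holds with the characteristic function of $\{f>0\}$ in place of $\beta_j(f)$.

Now apply the coarea formula to $\psi(u)\Div Y$. By Sard's theorem almost every level is regular. On such a level we use \eqref{eq:divY2} together with $\int_{\Sigma_t}K_\Sigma\le4\pi N$, which follows from Gauss--Bonnet and Lemma \ref{lem:topology}. The result is
\[
\int_{\{f>0\}}\psi(u)\Big(\frac\sca2f+\frac34\frac{|\nabla f|^2}f\Big)+\kappa\psi'(u)\ip{\nabla f}{\nabla u}\le4\pi N\int_0^T\psi\,dt .
\]
Thus the locally Lipschitz functions $\sqrt{f+\delta}$ are bounded in $W^{1,2}_{\rm loc}(\{0<u<T\})$ as $\delta\to0^+$. It follows that $s\in W^{1,2}_{\rm loc}$, and the last display is \eqref{eq:bochner-eps}.

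Finally, the locally Lipschitz field $f\nabla u$ satisfies $\Div(f\nabla u)=(2-\kappa)\ip{\nabla f}{\nabla u}$ almost everywhere. Testing with $\xi(u)$ gives \eqref{eq:identity-eps}.
\end{proof}

\subsection{The $4$-Hawking mass}
Set $s=\sqrt f$ and $Z=s\nabla u$, so that $|Z|^2=f^3$.

\begin{proposition}\label{prop:mono}
We have $s\in W^{1,2}_{\rm loc}(\{0<u<T\})$. For all $\psi,\xi\in C^\infty_c(0,T)$ with $\psi\ge0$,
\begin{align}
\int\psi(u)\Big(\frac\sca2f+3|\nabla s|^2\Big)+3\psi''(u)f^3&\le4\pi N\int_0^T\psi\,dt,\label{eq:mono}\\
2\int\xi(u)\ip{\nabla s}{Z}&=\int\xi'(u)f^3.\label{eq:identity}
\end{align}
\end{proposition}

\begin{proof}
Take $\psi=\eta^2$ in \eqref{eq:bochner-eps}, with $\eta\in C_c^\infty(0,T)$. The mixed term is at most $\eta^2|\nabla s_\eps|^2+36(\eta')^2f_\eps^3$ in absolute value. Hence $\int\eta(u_\eps)^2|\nabla s_\eps|^2$ is bounded independently of $\eps$. Since $u_\eps\to u$ uniformly and $s_\eps\to s$ in $L^8$, we deduce that $s_\eps\rightharpoonup s$ in $W^{1,2}_{\rm loc}(\{0<u<T\})$.

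Moreover, $Z_\eps\to Z$ in $L^{8/3}$, and along a subsequence $\kappa_\eps\to3$ almost everywhere on $\{f>0\}$. Therefore $\kappa_\eps Z_\eps\to3Z$ in $L^2$. Passing to the limit in \eqref{eq:identity-eps} gives \eqref{eq:identity}. In \eqref{eq:bochner-eps}, the term with $|\nabla s_\eps|^2$ is lower semicontinuous. The mixed term converges to $6\int\psi'(u)\ip{\nabla s}Z$, which equals $3\int\psi''(u)f^3$ by \eqref{eq:identity}.
\end{proof}

\begin{corollary}\label{cor:hawking}
If $\sca\ge0$ in $\Omega$, then for every nonnegative $\psi\in C^\infty_c(0,T)$,
\begin{equation}\label{eq:hawking}
\int\Big(\psi''(u)-\frac{\psi'(u)}u\Big)f^3\le\frac{4\pi N}3\int_0^T\psi\,dt .
\end{equation}
\end{corollary}

\begin{proof}
Expand $\int\psi(u)|\nabla s+Z/u|^2\ge0$ and use \eqref{eq:identity} with $\xi(t)=\psi(t)/t$. This gives $\int\psi(u)|\nabla s|^2\ge-\int\psi'(u)f^3/u$. Insert it in \eqref{eq:mono}.
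\end{proof}

\begin{remark}
Suppose that $N=1$ and that $u$ has no critical points. Then $W(t)=\int_{\{u=t\}}f^2$ satisfies $W'=\frac13\int_{\{u=t\}}Hf$, and \eqref{eq:hawking} says that $W''+(W/t)'\le4\pi/3$. This is exactly the monotonicity of
\[
\mathfrak m_H^{(4)}(t)=\frac{t^3}{8\pi}\Big[4\pi+\int_{\{u=t\}}\frac{9f^2}{u^2}-\int_{\{u=t\}}\frac{3f}uH\Big].
\]
Up to normalization, this is the $p$-Hawking mass of \cite{BF} evaluated at $p=4$. We will only use the weak formulations above.
\end{remark}

\section{Proof of the main results}\label{sec:main}

We first integrate the monotonicity formula from the pole, in sharp form and then under the spectral assumption. We then pass to the other exponents and turn to minimal hypersurfaces. Throughout, $\theta_\delta:\R\to[0,1]$ is a smooth function equal to $0$ on $(-\infty,\delta]$ and to $1$ on $[2\delta,+\infty)$, with $\delta|\theta_\delta'|+\delta^2|\theta_\delta''|\le C$.

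\subsection{Comparisons from the pole}

\begin{proof}[Proof of Theorem \ref{thm:bishop}]
Let $M$ be obtained by attaching an open collar to $\overline\Omega$, so that $N=1$. Given $0\le\omega\in C_c^\infty(0,T)$, set
\[
\psi(t)=\int_t^T\sigma\int_\sigma^T\frac{\omega(\lambda)}\lambda\,d\lambda\,d\sigma .
\]
This function is smooth and nonnegative on $[0,T]$, vanishes near $T$, and satisfies
\[
\psi''-\frac{\psi'}t=\omega,\qquad\int_0^T\psi\,dt=\frac13\int_0^Tt^2\omega\,dt .
\]
Use $\theta_\delta\psi$ in \eqref{eq:hawking}. The terms containing derivatives of $\theta_\delta$ are bounded by $C\delta^{-2}\int_{\{u<2\delta\}}f^3$, which tends to $0$ by Lemma \ref{lem:basic}(3). Hence $\int\omega(u)f^3\le\frac{4\pi}9\int_0^Tt^2\omega\,dt$. Letting $\omega$ increase to $1$ and recalling \eqref{eq:length}, we get
\[
\dist(o,\partial\Omega)\le\int_{\{u<T\}}f^3\le\frac{4\pi}{27}T^3 .
\]
The conclusion follows from \eqref{eq:T}. In a Euclidean ball of radius $r$, the potential is a multiple of $|x|^{1/3}$ and the capacity equals $4\pi/(27r)$.
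\end{proof}

\begin{proposition}\label{prop:main}
Assume \eqref{eq:spectral}. There is a constant $C_\gamma$, depending only on $\gamma$, such that for all $0<t\le T$,
\begin{equation}\label{eq:main}
\int_{\{u<t\}}f^3+\int Q\,(t-u)_+^2\,f\le C_\gamma\Big(N+\int_MV^{3/2}\Big)t^3 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\eta\in C^\infty_c(0,T)$ and $\phi=\eta(u)s$. This is a $W^{1,2}$ function with compact support, so it is admissible in \eqref{eq:spectral} by density. We omit the argument $u$ of $\eta$. Since $\nabla\phi=\eta\nabla s+\eta'Z$, identity \eqref{eq:identity} with $\xi=\eta\eta'$ gives
\begin{align}
\int|\nabla\phi|^2&=\int\eta^2|\nabla s|^2+\big(2(\eta')^2+\eta\eta''\big)f^3,\label{eq:a}\\
\int\ip{\nabla\phi}{\eta'Z}&=\int\Big(\frac32(\eta')^2+\frac12\eta\eta''\Big)f^3.\label{eq:b}
\end{align}
Take $\psi=\eta^2$ in \eqref{eq:mono} and use \eqref{eq:a}. The terms with $(\eta')^2$ cancel, and we are left with
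\begin{equation}\label{eq:star}
\int6|\nabla\phi|^2+\sca\phi^2+6\eta\eta''f^3\le8\pi N\int_0^T\eta^2\,dt .
\end{equation}
Expanding $\int|\nabla\phi-\frac32\eta'Z|^2\ge0$ and using \eqref{eq:b}, we also find
\begin{equation}\label{eq:c}
\int|\nabla\phi|^2\ge\int\Big(\frac94(\eta')^2+\frac32\eta\eta''\Big)f^3 .
\end{equation}
In \eqref{eq:star}, write $6=\gamma+(6-\gamma)$. Apply \eqref{eq:spectral} to the first part and \eqref{eq:c} to the second. With $a=\frac94(6-\gamma)>0$ and $b=6+\frac32(6-\gamma)>0$, this yields
\begin{equation}\label{eq:d}
\int\big(a(\eta')^2+b\,\eta\eta''\big)f^3+Q\eta^2f\le8\pi N\int_0^T\eta^2\,dt+\int V\eta^2f .
\end{equation}

Let $\eta_0$ be smooth and convex on $[0,T]$, with $0\le\eta_0(\sigma)\le(t-\sigma)_+$ and $\eta_0=0$ near $t$. Choose $\eta=\theta_\delta\eta_0$. On $[2\delta,T]$ we have $\eta\eta''\ge0$, while on $[0,2\delta]$ we have $|\eta\eta''|\le C\delta^{-2}$. By Lemma \ref{lem:basic}(3), the term with $\eta\eta''$ can be discarded as $\delta\to0^+$.

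Next let $\eta_0\to(t-\cdot)_+$, with $\eta_0'\to-1$ pointwise on $(0,t)$. Set $E=\int_{\{u<t\}}f^3$, which is finite. By Fatou's lemma and H\"older's inequality,
\[
aE+\int Q\,(t-u)_+^2f\le\frac{8\pi N}3t^3+t^2\|V\|_{L^{3/2}}E^{1/3}.
\]
Young's inequality absorbs the last term and gives \eqref{eq:main}.
\end{proof}

\subsection{From the exponent $4$ to the other exponents}

\begin{proposition}\label{prop:transfer}
Assume \eqref{eq:spectral}. Suppose either that $3\le p\le4$, or that $1<p<3$ and $Q\ge c(1+d)^{1-p}$ with $c>0$. Then
\begin{equation}\label{eq:penergy}
\int_{\{u<t\}}f^p\le Ct^p\qquad\text{for }1\le t\le T/2,
\end{equation}
where $C$ depends only on $p$, $\gamma$, $c$, $\|V\|_{L^{3/2}}$ and an upper bound for $N$.
\end{proposition}

\begin{proof}
For $p=3$ this is contained in \eqref{eq:main}, and for $p=4$ in \eqref{eq:length}. H\"older's inequality gives the exponents in between.

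Let $1<p<3$ and $1\le t\le T$. Put $k=4-p\in(1,3)$, $\rho=1+d$, $\tau=(t-u)_+$, and
\[
I=\int\tau^kf^p,\qquad J=\int_{\{u<t\}}\rho^kf^4 .
\]
Both integrals are finite. Choosing $\zeta=\tau\rho^k$ in \eqref{eq:flux} and applying H\"older's inequality, we get
\[
J\le t+k\int\tau\rho^{k-1}f^3\le t+kJ^{1-1/k}I^{1/k}.
\]
Hence $J\le C(t+I)$. On the other hand,
\[
\tau^kf^p=\big(\tau^3\rho^{1-p}f\big)^{k/3}\big(\rho^kf^4\big)^{1-k/3},
\]
and $\int\tau^3\rho^{1-p}f\le Ct^4$ by \eqref{eq:main}. Therefore
\[
I\le C\,(t^4)^{k/3}(t+I)^{1-k/3}.
\]
If $I\ge t$, this gives $I\le Ct^4$. If $I<t$, the same bound holds because $t\ge1$. Since $\tau\ge t/2$ on $\{u<t/2\}$, we conclude that $\int_{\{u<t/2\}}f^p\le Ct^{4-k}=Ct^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:type}]
Let $e$ be the number of ends. It suffices to consider a smooth compact connected domain $K$ containing $o$. For large $r$, take a smooth bounded connected domain containing $K$ and the ball $B_r(o)$, and add to it the bounded components of its complement. The resulting domain $\Omega$ has $N\le b_1(M)+e$. All constants below are thus independent of $r$.

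By \eqref{eq:length} and \eqref{eq:main}, we have $r\le CT^3$, so $T\to+\infty$ as $r\to+\infty$. By Lemma \ref{lem:basic}(2), there is $t_0\ge1$, independent of $r$, such that $u\le t_0$ on $K$. Let $m$ be the largest integer with $2^{m+1}t_0\le T$, and define
\[
v=\min\Big\{1,\Big(1-\frac{\log_2(u/t_0)}m\Big)_+\Big\}.
\]
This function equals $1$ on $K$ and has compact support in $\Omega$. By \eqref{eq:penergy},
\[
\capa_p(K,M)\le\int|\nabla v|^p\le\frac C{m^p}\sum_{i=1}^m\frac1{(2^it_0)^p}\int_{\{u<2^it_0\}}f^p\le Cm^{1-p}.
\]
As $r\to+\infty$, we have $m\to+\infty$, and the right-hand side tends to $0$.
\end{proof}

\begin{corollary}\label{cor:huber}
Let $(P,g_0)$ be a closed Riemannian $3$-manifold and $S\subset P$ a nonempty closed set. Suppose that $M=P\smallsetminus S$ is nonempty and connected, with finitely many ends and finite first Betti number. Suppose that $M$ carries a complete metric $g$ with $\sca_-\in L^{3/2}(M,g)$ and $\lambda g_0\le g\le C\lambda g_0$, for some positive function $\lambda$ and some constant $C$. Then $S$ is finite.
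\end{corollary}

\begin{proof}
The $3$-energies of $g$ and $g_0$ are comparable, so $(M,g_0)$ is $3$-parabolic by Theorem \ref{thm:type}. Thus $S$ has zero $3$-capacity in $P$, and hence Hausdorff dimension zero \cite[Chapter 2]{HKM}. In particular, $S$ is totally disconnected. Distinct points of $S$ then determine distinct ends of $M$.
\end{proof}

\subsection{Stable minimal hypersurfaces}
Let $M^3\to X^4$ be a two-sided minimal immersion with second fundamental form $A$, and set $q=|A|^2+\Ric_X(n,n)$. Stability means that
\begin{equation}\label{eq:stability}
\int_Mq\,\phi^2\le\int_M|\nabla\phi|^2\qquad\text{for all }\phi\in C_c^\infty(M).
\end{equation}
The Gauss equation gives $2q=\sca_X-\sca+|A|^2$. Hence a stable $M$ satisfies
\begin{equation}\label{eq:SY}
\int_M2|\nabla\phi|^2+\sca\phi^2\ge\int_M\sca_X\phi^2 .
\end{equation}
To handle arbitrary topology in case (a), we use the spectral splitting theorem of Antonelli--Pozzetta--Xu and Catino--Mari--Mastrolia--Roncoroni. Its application to stable hypersurfaces is already in \cite{CMMR}.

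\begin{theorem}[\cite{APX,CMMR}]\label{thm:split}
Let $M$ be a complete $3$-manifold with at least two ends, and let $\Ric_{\min}$ be the lowest eigenvalue of its Ricci tensor. Suppose that, for some $0\le\alpha<2$,
\[
\int_M\alpha|\nabla\phi|^2+\Ric_{\min}\phi^2\ge0\qquad\text{for all }\phi\in C^\infty_c(M).
\]
Then $M$ is isometric to the product of $\R$ with a closed surface.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
In both cases $\Ric_X\ge0$, so $q\ge0$, and we must show that $q\equiv0$. If $M$ is compact, take $\phi=1$ in \eqref{eq:stability}. If $M$ is $2$-parabolic, take functions equal to $1$ on an arbitrary compact set and with arbitrarily small energy. It therefore suffices to prove parabolicity in the noncompact case.

The intrinsic distance dominates the ambient one, so $\sca_X\ge c'(1+d)^{-1}$ along $M$ for some $c'>0$. By \eqref{eq:SY}, condition \eqref{eq:spectral} holds with $\gamma=2$, $V=0$ and $Q=c'(1+d)^{-1}$. In case (b), Theorem \ref{thm:type}(2) with $p=2$ concludes the proof.

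In case (a), stability is equivalent to the existence of a positive Jacobi field \cite{FCS}, so it passes to the universal cover. We may thus assume that $M$ is simply connected. If $M$ has one end, we are in case (b). Otherwise, let $e_1,e_2,e_3$ be an orthonormal tangent frame. Since $A$ is trace-free, the Gauss equation gives
\[
\Ric(e_1,e_1)=\sec_X(e_1,e_2)+\sec_X(e_1,e_3)-|Ae_1|^2\ge-\tfrac23|A|^2\ge-\tfrac23q .
\]
By \eqref{eq:stability}, Theorem \ref{thm:split} applies with $\alpha=2/3$. Hence $M$ is a cylinder over a closed surface, and so it is parabolic.
\end{proof}

The next statement is a $3$-dimensional counterpart of \cite{FC}.

\begin{corollary}\label{cor:index}
Let $M^3\to X^4$ be a connected, complete, noncompact, two-sided minimal immersion of finite index, with finitely many ends and finite first Betti number. If $\sca_X\ge0$, then $M$ is conformally parabolic. If moreover $\Ric_X\ge0$ and $\sca_X\ge c(1+d_X)^{-1}$ with $c>0$, then $\int_M|A|^2+\Ric_X(n,n)<+\infty$.
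\end{corollary}

\begin{proof}
Finite index implies stability outside a compact set \cite{FC}. Choose smooth functions with $\chi_1^2+\chi_2^2=1$, such that $\chi_1$ has compact support and $\chi_2$ vanishes near that compact set. Apply \eqref{eq:stability} to $\chi_2\phi$ and use
\[
|\nabla\phi|^2=\sum_{i=1}^2\Big(|\nabla(\chi_i\phi)|^2-|\nabla\chi_i|^2\phi^2\Big).
\]
We obtain $\int_Mq\phi^2\le\int_M|\nabla\phi|^2+V_0\phi^2$, where $V_0=|q|\chi_1^2+\sum_i|\nabla\chi_i|^2$ is bounded and compactly supported. Thus \eqref{eq:spectral} holds with $\gamma=2$, $V=2V_0$ and $Q=\sca_X$. The first claim is Theorem \ref{thm:type}(1). Under the further assumptions, $q\ge0$ and $M$ is $2$-parabolic, so $\int_Mq\le\int_MV_0$.
\end{proof}

\subsection{Sharpness}\label{sec:sharp}
For $a>0$, consider on $\R^3$ the complete metric
\[
g_a=dr^2+\varphi^2g_{\mathbb S^2},\qquad\varphi(r)=r(1+r^2)^{(a-1)/2}.
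\]
It is $p$-parabolic if and only if $\int^{+\infty}\varphi^{-2/(p-1)}dr$ diverges, that is, if and only if $2a\le p-1$.

\smallskip
\emph{Decay of $Q$.} For $a<1$, a direct computation gives $\Ric\ge c(1+r)^{-2}$ and $\sca\ge c(1+r)^{-2a}$. Taking $2a$ slightly larger than $p-1$ shows that the exponent in Theorem \ref{thm:type}(2) is optimal.

\smallskip
\emph{Integrability of $V$.} For $a>1$, the metric $g_a$ is not $3$-parabolic and $\sca=O(r^{-2})$. Thus $\sca_-\in L^\ell$ for every $\ell>a+1/2$, and $a$ can be taken arbitrarily close to $1$.

\smallskip
\emph{The constant $6$.} Hyperbolic space has $\sca=-6$ and bottom of the spectrum equal to $1$. It satisfies \eqref{eq:spectral} with $\gamma=6$ and $V=Q=0$, and it is not $p$-parabolic for any $p$.

\smallskip
\emph{Topology.} Join round spheres by identical necks of positive scalar curvature, along either a trivalent tree or the lattice $\mathbb Z^5$. The first manifold is simply connected and the second has one end. Both have uniformly positive scalar curvature and bounded geometry. Neither is $p$-parabolic for $p\le4$, by the invariance of type under rough isometries \cite{Hol}.

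\smallskip
\emph{Decay in Theorem \ref{thm:stable}(b).} Let $1/2<a<1$. Since $g_a$ is not parabolic, there is a smooth positive bounded radial function $w$ such that $-\Delta w$ is nonnegative, nonzero and compactly supported. It satisfies $|\nabla^2w|=O(r^{-1-2a})$. For small $\eps>0$, put $\Phi=1+\eps w$ and
\[
X=\big(\R^3\times\mathbb S^1,\ g_a+\Phi^2d\theta^2\big).
\]
The Ricci tensor of $X$ equals $\Ric_{g_a}-\nabla^2\Phi/\Phi$ along $\R^3$ and $-\Delta\Phi/\Phi$ along the circle, with no mixed terms. Hence $\Ric_X\ge0$ and $\sca_X\ge c(1+r)^{-2a}$. The slice $\R^3\times\{\theta\}$ is totally geodesic, and it is stable because $\Phi$ is a positive Jacobi field. However, $\Ric_X(n,n)=-\Delta\Phi/\Phi$ does not vanish identically.

\end{document}
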